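# Resonant tori of multiplicity at least two need not leave a lower-dimensional KAM torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** A resonant torus of a convex integrable Hamiltonian is foliated by lower-dimensional tori. It has long been expected that, if their frequency is Diophantine, at least one of them survives every small perturbation. This is known when the leaves have dimension one or codimension one. We show that it fails in all other dimensions, for every convex analytic Hamiltonian and every Diophantine frequency, when survival is understood in the usual analytic sense of KAM theory. Further examples exclude tori that are merely Hölder close to the unperturbed ones.

## 1. Introduction

### 1.1. The problem

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. We use angles $q=(\theta,x)\in\mathbb T^d\times\mathbb T^r$ and actions $p=(I,y)\in\mathbb R^d\times\mathbb R^r$. Let $H_0(p)$ be real analytic near $0$, with
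$$\nabla H_0(0)=(\omega,0),\qquad |j\cdot\omega|\ge\gamma|j|^{-\tau}\quad(0\ne j\in\mathbb Z^d).\tag{1.1}$$
Put $Q=D^2H_0(0)$ and let $Q_{yy}$ be its lower $r\times r$ block. We call $H_0$ convex if $Q>0$.

An **$\omega$-torus** of a Hamiltonian is a continuous map
$$K(\varphi)=\big(\varphi+u(\varphi),\,X(\varphi),\,Y(\varphi)\big),\qquad (u,X,Y):\mathbb T^d\to\mathbb R^d\times\mathbb R^r\times\mathbb R^{d+r},$$
such that $t\mapsto K(\varphi+\omega t)$ is an orbit for every $\varphi$. The resonant torus $\{p=0\}$ of $H_0$ is foliated by the $\omega$-tori $K_\beta(\varphi)=(\varphi,\beta,0)$.

> **Problem.** Let $H_0$ be convex. Does $H_0+\varepsilon f$ have an $\omega$-torus close to some $K_\beta$, for every analytic $f$ and all small $\varepsilon$?

This is the prescribed-frequency form of the long-standing conjecture on the survival of lower-dimensional tori at resonances [KP]. Corsi and Gentile [CG, §1] state it as open for $r>1$, and record the common belief that no assumption on $f$ is needed.

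### 1.2. Previous results

For arbitrary perturbations of a convex $H_0$, the answer is yes in two cases:

- $d=1$, by Bernstein and Katok [BK];
- $r=1$, by C.-Q. Cheng [Ch].

For $d,r\ge2$, the results for convex $H_0$ assume a nondegeneracy condition on $f$. Treshchev [T] treated hyperbolic tori. Cheng–Wang [CW] and Cong–Küpper–Li–You [CKLY] obtained tori for most frequencies. Qian–Li–Yang [QLY] did so under a nondegeneracy condition of finite order.

Without nondegeneracy, Corsi and Gentile [CG] proved existence for every $r$ in the forced system $\ddot x=-\varepsilon\partial_xf(\omega t,x)$, provided the forcing is time-reversible. The preprint [Tr], on non-convex $H_0$, is discussed below.

### 1.3. New results

We write $\|\cdot\|$ for the supremum norm on $\mathbb T^d$ and $[\cdot]_\alpha$ for the Hölder seminorm. The norm $\|\cdot\|_\sigma$ is the supremum on $|\operatorname{Im}\varphi|<\sigma$, and is infinite if there is no holomorphic extension. Let $\mathcal E$ be the Fréchet space of real entire functions of $(q,p)$, periodic in $q$, that vanish at $p=0$.

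**Theorem 1.** *Let $d,r\ge2$ and assume (1.1). Suppose that $Q$ is invertible and $Q_{yy}>0$, as is the case for every convex $H_0$. There are $R>0$, $f\in\mathcal E$ and positive $\varepsilon_n\to0$ such that $H_0+\varepsilon_nf$ has no $\omega$-torus with*
$$\|K-K_\beta\|_{1/n}\le R$$
*for any $\beta$. Such $f$ are residual in a nonempty open subset of $\mathcal E$.*

So for one fixed entire perturbation, no family of $\omega$-tori converges to an unperturbed torus on any complex strip as $\varepsilon\to0$. The range $d,r\ge2$ is exactly the range left open by [BK] and [Ch].

The next two theorems exclude much rougher tori. An $\omega$-torus is a **graph** if $\mathrm{id}+u$ is a homeomorphism of $\mathbb T^d$. Its image then has the equation $x=\Xi(\theta)$ in the angles, where $X=\Xi\circ(\mathrm{id}+u)$.

**Theorem 2.** *Let $H_0=\omega\cdot I+\frac12|p|^2$, $d\ge2$, $r\ge4$ and $0<\alpha\le1$. There are real analytic $P_n$, tending to zero uniformly on a fixed complex neighbourhood of $\{p=0\}$, with the following property. For every $L$ and all large $n$, the Hamiltonian $H_0+P_n$ has no $\omega$-torus with $[u]_\alpha+[X]_\alpha\le L$. If $d=2$, it also has no $\omega$-torus that is a graph with $[\Xi]_\alpha\le L$.*

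**Theorem 3.** *Let $H_0=\omega\cdot I+\frac12|p|^2$ and $d,r\ge2$.*

*(a) There are $f\in C^\infty$ and positive $\varepsilon_n\to0$ such that, for every $\alpha\in(0,1]$, every $L$ and all large $n$, the Hamiltonian $H_0+\varepsilon_nf$ has no $\omega$-torus with $\|K-K_\beta\|_{C^\alpha}\le L$.*

*(b) If $d=2$, there are $c_0>0$ and $P_n\to0$ in $C^\infty$ such that $H_0+P_n$ has no $\omega$-torus that is a graph with $\operatorname{osc}X\le c_0$.*

**Scope.** The frequency is prescribed, so these theorems do not contradict statements about most frequencies or most $\varepsilon$. We do not decide the case of a fixed analytic $f$ and merely Hölder tori, nor the case of perturbations independent of the actions.

The preprint [Tr] asserts persistence for every $r$ in a non-convex class containing $\omega\cdot I-\frac12|I|^2+\frac12|y|^2$. Theorem 1 applies to this Hamiltonian. For $d,r\ge2$ it is therefore incompatible with the uniform analytic bounds asserted for the construction in [Tr, §3]. The normal form used there has no term bilinear in $x$ and $y$, and such a term drives our examples.

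### 1.4. The method

Our reduction resembles that of H. Cheng, de la Llave and Wang [CLW]. They write a response solution as an equilibrium of the averaged equation plus a correction. They control the correction by inverting the Fourier multiplier that the perturbation itself creates at that equilibrium, while terms vanishing to high order are negligible. This gives existence when the averaged linearization has no imaginary spectrum.

We use a similar reduction as an a priori estimate on every possible torus. We arrange that the multiplier has a real zero at *every* averaged equilibrium, and tune that zero to a Fourier mode. We then make the nonlinear terms too flat to balance a forcing in that mode.

The real zeros come from a gyroscopic (magnetic) term, which exists only when $r\ge2$. It corresponds to the term that reversibility cancels in [CG, §1.2]. In Theorem 1, flatness is obtained by using near-resonances to change normal form coefficients, a device familiar from work on divergent normal forms (see [F]).

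Throughout, $\partial_\omega=\omega\cdot\partial_\varphi$, the mean of $g$ is $\langle g\rangle$, and its Fourier coefficients are $\hat g_j$. The standard symplectic matrix is $\mathbb J$.

## 2. Two elementary lemmas

Call $\Omega\in\mathbb R$ **$C$-good** if $|j\cdot\omega-\Omega|\ge(2+|j|)^{-C}$ for all $j\in\mathbb Z^d$, and **good** if this holds for some $C$.

**Lemma 2.1.** *Let $d\ge2$ and let $\Omega$ be $C$-good.*

*(a) The $(C+d+1)$-good numbers have Lebesgue density one at $\Omega$.*

*(b) For each integer $m\ge1$ there are $C'$ and $k_n\in\mathbb Z^d$ with $|k_n|\to\infty$, $k_n\cdot\omega/m\to\Omega$, and*
$$|j\cdot\omega-k_n\cdot\omega/m|\ge(2+|j|)^{-C'}$$
*for all $j$, with the sole exception of $j=k_n$ when $m=1$.*

*Proof.* (a) The interval $|s-j\cdot\omega|<(2+|j|)^{-C-d-1}$ can meet $(\Omega-t,\Omega+t)$ only if $(2+|j|)^{-C}\le2t$. Its length is then at most $4t(2+|j|)^{-d-1}$. The sum over these $j$ is $o(t)$.

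(b) For small $t$, Dirichlet's theorem gives $l\ne0$ with $|l|=O(1/t)$ and $|l\cdot\omega|\le t$. By (1.1), $|l\cdot\omega|\ge ct^\tau$. Hence some $k\in e_1+m\mathbb Zl$ satisfies
$$0<k\cdot\omega/m-\Omega\le t,\qquad |k|=O(t^{-\tau-1}).$$
Let $t\to0$ along a sequence. If $t\le\frac12(2+|j|)^{-C}$, the required bound follows from the goodness of $\Omega$. Otherwise $|k|$ is at most a fixed power of $2+|j|$, and we apply (1.1) to $mj-k$. This vector is never zero when $m\ge2$. ∎

If $\|g\|_s\le\Gamma$ and $|\hat g_j|\le(2+|j|)^aE$ for all $j$, then splitting the Fourier series at $|j|=T\ge1$ gives
$$\|g\|\le C\big(T^{a+d}E+\Gamma e^{-sT/2}\big),\qquad C=C(a,d,s).\tag{2.1}$$

Let $(\theta,I,\zeta)$ be symplectic coordinates, put $w=(I,\zeta)$, and let $\mathcal H$ be a constant invertible symmetric matrix. An $\omega$-torus $(\varphi+u(\varphi),w(\varphi))$ of the Hamiltonian
$$\omega\cdot I+\tfrac12w\cdot\mathcal Hw+O(|w|^3)$$
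satisfies $\mathcal Lw=O(\|w\|^2)$, where
$$\mathcal Lw=\big(\langle(\mathcal Hw)_I\rangle,\ \partial_\omega I,\ \partial_\omega\zeta-\mathbb J(\mathcal Hw)_\zeta\big).$$
The first component comes from averaging the equation for $\theta$.

Suppose that every eigenvalue $\Lambda$ of $\mathbb J\mathcal H_{\zeta\zeta}$ satisfies
$$|i\,j\cdot\omega-\Lambda|\ge\gamma'(2+|j|)^{-\tau'}\qquad(j\in\mathbb Z^d).\tag{2.2}$$
On the zero mode, $\mathcal L$ is inverted by $\mathcal H^{-1}$. On the other modes it is block triangular. Cramer's rule therefore gives, mode by mode,
$$|\hat w_j|\le\Gamma(2+|j|)^a\|\mathcal Lw\|.\tag{2.3}$$
Here $a$ depends only on $\tau,\tau'$ and the dimensions, and $\Gamma$ is polynomially bounded in $1/\gamma'$ and $\|\mathcal H^{\pm1}\|$.

**Lemma 2.2.** *Let $\Gamma\ge1$. Assume (2.3), $\|w\|_s\le\Gamma$ and $\|\mathcal Lw\|\le\Gamma\|w\|^2$. Then $w=0$ or $\|w\|\ge c\,\Gamma^{-4}$, where $c=c(a,d,s)>0$.*

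*Proof.* Suppose $0<\varrho=\|w\|\le1$. With $T=\varrho^{-1/(2a+2d)}$, estimate (2.1) gives $\varrho\le C\Gamma^2\varrho^{3/2}$. ∎

## 3. Proof of Theorem 1

### 3.1. Gyroscopic perturbations

For $f\in\mathcal E$, let $W(x)$ be the $\theta$-average of $\partial_pf(\theta,x,0)$, and put
$$Z(x,p)=\tfrac12p\cdot Qp+W(x)\cdot p.$$
The critical points of $Z$ lie on the compact graph $p=-Q^{-1}W(x)$. Call $f$ **gyroscopic** if at each of them:

- $p\ne0$ and $D^2Z$ is invertible;
- $\mathbb JD^2_{(x,y)}Z$ is invertible and has a simple purely imaginary eigenvalue.

This is an open condition, because simple imaginary eigenvalues of Hamiltonian matrices remain imaginary under perturbation.

Gyroscopic perturbations exist. Choose $a,b\in\mathbb R^r$ orthonormal for the form $Q_{yy}$, with $a$ parallel to $e_1$. Set
$$v(x)=\Big(1+\eta\sum_{l=1}^r\cos x_l\Big)(a\cos x_1+b\sin x_1),\qquad f=p\cdot Q(0,v(x)).$$
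Then
$$Z=\tfrac12\big(p+(0,v)\big)\cdot Q\big(p+(0,v)\big)-\tfrac12\Big(1+\eta\sum_l\cos x_l\Big)^2.$$
For small $\eta\ne0$ the critical points are $x\in\{0,\pi\}^r$, $p=-(0,v(x))\ne0$. They are nondegenerate both in $(x,p)$ and in $(x,y)$.

As $\eta\to0$, the linearized equations in the variables $x$ and $\tilde y=y+v(x)$ tend to
$$\dot x=Q_{yy}\tilde y,\qquad \dot{\tilde y}=\pm(be_1^T-e_1b^T)Q_{yy}\tilde y.$$
The last matrix is similar to a real antisymmetric matrix of rank two. It has a simple nonzero imaginary eigenvalue, so $f$ is gyroscopic for small $\eta\ne0$.

### 3.2. Reduction to a density statement

Fix $R\in(0,1]$ such that $H_0$ is holomorphic near $\{|p|\le R\}$ and $|\nabla H_0(p)-\nabla H_0(0)|\ge c|p|$ there. For $0<\sigma\le1$, a **$\sigma$-torus** will mean an $\omega$-torus with $\|K-K_\beta\|_\sigma\le R$ for some $\beta$. Montel's theorem gives the following.

**Compactness.** *If $H_n\to H$ in $C^1$ on $\{|p|\le R\}$ and $K_n$ is a $\sigma$-torus of $H_n$, then a subsequence converges uniformly on $|\operatorname{Im}\varphi|\le\sigma/2$ to a $\sigma$-torus of $H$.*

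In particular, having no $\sigma$-torus is an open condition. Below, "polynomial" means trigonometric polynomial in the angles and ordinary polynomial in the other variables.

**Proposition 3.1.** *Let $f$ be a gyroscopic polynomial, $S\ge3$ and $0<\sigma\le1$. For every small $\varepsilon>0$ there is $g\in\mathcal E$, of size $O(\varepsilon)$ on $\{|\operatorname{Im}q|\le S,\ |p|\le S\}$, such that $H_0+\varepsilon(f+g)$ has no $\sigma$-torus.*

Consider the gyroscopic $f$ for which $H_0+\varepsilon f$ has no $(1/n)$-torus for some $\varepsilon\in(0,1/n)$. They form an open set, which by the proposition is dense among the gyroscopic perturbations. Baire's theorem then gives Theorem 1.

To prove the proposition, fix an integer $N$ with
$$N\sigma\ge6(S+3).\tag{3.1}$$
Replace $p$ by $\varepsilon p$ and divide the Hamiltonian by $\varepsilon$. Up to a constant it becomes
$$H=\omega\cdot I+\varepsilon F_\varepsilon(q,p).$$
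Here $F_\varepsilon$ is analytic in $\varepsilon$ with polynomial Taylor coefficients, and the $\theta$-average of $F_0$ is $Z$. Adding $E(q,p)$ to $H$ amounts to adding $E(q,p/\varepsilon)$ to $f$. We keep the name $\sigma$-torus for the rescaled objects.

### 3.3. Corrections and normal tori

Write $\xi=(x,p)$, and let $\xi_1,\dots,\xi_{l_0}$ be the critical points of $Z$. They have distinct $x$-components and nonzero $p$-components. So there is a finite-dimensional space $\mathcal V$ of polynomials in $\xi$, divisible by $p\cdot p$ and of degree at most $N+2$ in $p$, that maps isomorphically onto the $N$-jets at these points. The same is true at nearby complex points, with holomorphic inverse.

A **correction** is a real analytic map $\theta\mapsto E(\theta,\cdot)\in\mathcal V$ that is holomorphic for $|\operatorname{Im}\theta|\le S+1$. Its size is its supremum on that strip. Consider graphs $\xi=\xi_l(\theta)$ that are holomorphic on this strip and close to the points $\xi_l$. Any real holomorphic $N$-jets along these graphs are realized by a correction of comparable size.

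A correction of size $O(\varepsilon^{N+3})$ changes $f$ by $O(\varepsilon)$ and preserves $f|_{p=0}=0$. **It suffices to find such a correction after which there is no $\sigma$-torus.** By openness, we can then truncate its Fourier series to make it entire.

Near each graph we will use symplectic coordinates $(\theta,w)$, where
$$w=(I,z,\zeta'),\quad z\in\mathbb C,\quad\zeta'\in\mathbb R^{2r-2},\qquad J=|z|^2,\qquad w'=(I,\zeta').$$
Our convention is $\dot z=i\partial_{\bar z}H$. Every chart will be holomorphic near $\{|\operatorname{Im}\theta|\le S+2,\ w=0\}$. On that set the new and old $\theta$ will differ by $O(\varepsilon)$.

Call the torus $\{w=0\}$ **normal** if, in such a chart and up to a constant,
$$H=\omega\cdot I+h(J,w')+O(|w|^{N+1}),\qquad h=\Omega J+\tfrac12w'\cdot\mathcal H'w'+O(|w|^3),\tag{3.2}$$
where:

- $h$ is a polynomial and $\Omega$ is good;
- $\mathcal H'$ is invertible;
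- the eigenvalues of $\mathbb J\mathcal H'_{\zeta'\zeta'}$ satisfy (2.2) for some $\gamma',\tau'>0$.

**Normalization.** Give $I$ weight $2$, and give $z,\bar z,\zeta'$ weight $1$. The Poisson bracket of terms of weights $m_1,m_2$ has weight $m_1+m_2-2$. Say that $e^{ij\cdot\theta}z^a\bar z^bg(w')$ has *harmonic* $(j,a-b)$.

Suppose that, modulo $O(|w|^{N+1})$, the Hamiltonian is a polynomial with the same linear and quadratic parts as in (3.2). Suppose its harmonics lie in a group $\mathbb Z(j_0,n_0)$ with $n_0\neq0$. Assume also that
$$i(j\cdot\omega+n\Omega)\notin\operatorname{span}_{\mathbb Z}\operatorname{spec}(\mathbb J\mathcal H'_{\zeta'\zeta'})\qquad(j\in\mathbb Z^d,\ n\in\mathbb Z\setminus\{0\}).\tag{3.3}$$
This excludes only countably many $\Omega$.

The bracket with the weight-two part of $H$ is then invertible on the terms of any given weight and nonzero harmonic in the group. So the usual Birkhoff procedure removes all nonzero harmonics up to weight $2N$. Terms of higher weight are $O(|w|^{N+1})$, and we obtain the form (3.2).

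The generating functions are polynomials of order $O(|w|^3)$. Their time-one maps fix the torus pointwise, preserve the quadratic part, and are holomorphic on the required set.

### 3.4. Locating all the tori

**Lemma 3.2.** *For small $\varepsilon$, after a correction of size $O(\varepsilon^{N+3})$, there are normal tori $\mathcal T_1,\dots,\mathcal T_{l_0}$, and every $\sigma$-torus parametrizes one of them.*

*Proof. Construction.* Finitely many averaging steps, with polynomial generating functions, give a symplectic map $\Phi=\mathrm{id}+O(\varepsilon)$ with
$$H\circ\Phi=\omega\cdot I+\varepsilon Z_\varepsilon(\xi)+O(\varepsilon^{N+3}),\qquad Z_\varepsilon=Z+O(\varepsilon).$$
These estimates hold on any fixed bounded complex domain. The function $Z_\varepsilon$ has critical points $\xi_l^\varepsilon=\xi_l+O(\varepsilon)$. Put $\mathcal T_l=\Phi(\mathbb T^d\times\{\xi_l^\varepsilon\})$.

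Translate $\xi_l^\varepsilon$ to the origin. Split off the simple imaginary eigenvalue by a linear symplectic change of $(x,y)$. Remove the terms bilinear in $I$ and $z$ by a translation of $z$ linear in $I$, with the accompanying shift of $\theta$. These changes are bounded uniformly in $\varepsilon$. The quadratic part of $Z_\varepsilon$ becomes
$$\Omega^0J+\tfrac12w'\cdot\mathcal H^0w',$$
where $\Omega^0$, $\mathcal H^0$ and $\mathcal H^0_{\zeta'\zeta'}$ have uniformly bounded inverses.

Choose $t$ within $\varepsilon^{N+3}$ of $\varepsilon$, and put $\mathcal H'=t\mathcal H^0$. Then choose $\Omega$ within $\varepsilon^{N+3}$ of $\varepsilon\Omega^0$. We require (3.3), and that $\pm i\Omega$ and the eigenvalues of $\mathbb J\mathcal H'_{\zeta'\zeta'}$ satisfy (2.2) with $\gamma'=\varepsilon^{N+4}$ and $\tau'=d+1$. This is possible because the excluded sets of $t$ and $\Omega$ have measure $O(\varepsilon^{N+4})$.

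One correction of size $O(\varepsilon^{N+3})$ cancels the $N$-jet of the averaging remainder along every $\mathcal T_l$ and changes the quadratic part to $\Omega J+\frac12w'\cdot\mathcal H'w'$. Normalization, with the group $\mathbb Z(0,1)$, shows that each $\mathcal T_l$ is normal.

*Uniqueness.* Let $K$ be a $\sigma$-torus. In the unscaled variables, $\|\partial_\omega Y\|_\sigma=O(\varepsilon)$. By (1.1), $\|Y-\langle Y\rangle\|_{\sigma/2}=O(\varepsilon)$. Averaging the equation for $q$ gives $\nabla H_0(\langle Y\rangle)=\nabla H_0(0)+O(\varepsilon)$, so $\langle Y\rangle=O(\varepsilon)$.

Thus the rescaled torus stays in a fixed bounded complex domain for $|\operatorname{Im}\varphi|\le\sigma/2$. Write $\Phi^{-1}K=(\varphi+u,\xi(\varphi))$. The corrected Hamiltonian in these coordinates is $\omega\cdot I+\varepsilon G$, where $G=Z+O(\varepsilon)$ and $dG=0$ on the tori $\xi=\xi_l^\varepsilon$.

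Since $\|\partial_\omega\xi\|_{\sigma/2}=O(\varepsilon)$, we have $\|\xi-\langle\xi\rangle\|=O(\varepsilon)$. Averaging the equations for $\theta,x,y$ gives $\langle\partial_\xi G\rangle=0$. Hence $\varrho:=\|\xi-\xi_l^\varepsilon\|=O(\varepsilon)$ for some $l$.

Along the torus,
$$\partial_\xi G=D^2Z(\xi_l)(\xi-\xi_l^\varepsilon)+O(\varepsilon\varrho),$$
so $|\langle\xi\rangle-\xi_l^\varepsilon|\le C\varepsilon\varrho$. Also $\|\partial_\omega\xi\|\le C\varepsilon\varrho$. By (2.1),
$$\varrho\le C\big(T^{\tau+d}\varepsilon\varrho+e^{-\sigma T/4}\big).$$
Taking $T=\varepsilon^{-1/(2\tau+2d)}$ shows that $\varrho$ is smaller than every power of $\varepsilon$.

Finally, apply Lemma 2.2 in the coordinates preceding the Birkhoff normalization. There $a$ is independent of $\varepsilon$ and $\Gamma$ is a fixed power of $1/\varepsilon$. Therefore $\varrho=0$. ∎

From now on $\varepsilon$ is fixed. Consider the property

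> $(U_l)$: the tori $\mathcal T_1,\dots,\mathcal T_l$ are normal, and every $\sigma$-torus parametrizes one of them.

We have $(U_{l_0})$ and want $(U_0)$. It suffices to pass from $(U_l)$ to $(U_{l-1})$ by an arbitrarily small correction.

To **add** a function $g$, written in the chart of $\mathcal T_l$, will mean to add the correction whose $N$-jet is that of $g$ along $\mathcal T_l$ and is zero along the other graphs. The tori $\mathcal T_{l'}$ with $l'<l$ remain normal.

Suppose we add $g_n\to0$. By compactness, any sequence of $\sigma$-tori of the new Hamiltonians has a subsequence converging to some $\mathcal T_{l'}$ with $l'\le l$. In the chart of that torus, $\|w_n\|_{\sigma/2}\to0$. If $l'<l$, Lemma 2.2 gives $w_n=0$ for large $n$. So only tori converging to $\mathcal T_l$ need attention.

### 3.5. Removing the twist

In the chart (3.2) of $\mathcal T_l$, let $w'_*(J)=O(J)$ be the local solution of $\partial_{w'}h(J,w')=0$. Write
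$$h(J,w'_*(J))=\Omega J+c_2J^2+c_3J^3+\cdots.$$

**Lemma 3.3.** *By an arbitrarily small correction that preserves $(U_l)$, and a change of chart, we can arrange that $c_2=\dots=c_N=0$.*

*Proof.* Let $c_{m-1}$ be the first nonzero coefficient, where $3\le m\le N+1$. Take $k_n$ from Lemma 2.1(b). By Lemma 2.1(a), choose $\Omega_n$ that satisfy (3.3), are good with a constant independent of $n$, and are such that
$$\mu_n:=m\Omega_n-k_n\cdot\omega$$
has the sign of $c_{m-1}$, with $0<|\mu_n|<e^{-|k_n|^2}$. Add
$$g_n=(\Omega_n-\Omega)J+\delta_n(b+\bar b),\qquad b=z^me^{-ik_n\cdot\theta},\qquad\delta_n=\frac{\sqrt{c_{m-1}\mu_n}}m.$$
Then $g_n\to0$ on every complex strip.

Since $m\ge3$ and the $\Omega_n$ are uniformly good, Lemma 2.2 applies in the old chart with constants independent of $n$. So for large $n$ no new $\sigma$-torus appears. Fix such an $n$ and drop the subscript on $k,\mu,\delta$.

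Normalize, using the group $\mathbb Z(-k,m)$. If $H_2$ is the weight-two part of the new Hamiltonian, then
$$\{b,H_2\}=i\mu b,\qquad\{b,\bar b\}=im^2J^{m-1}.$$
The first generating function is $\chi=-i\delta(b-\bar b)/\mu$.

Every other term of nonzero harmonic that arises has weight greater than $m$. A new term of zero harmonic involves at least two factors of nonzero harmonic. Hence the only such term of weight at most $2m-2$ is
$$\tfrac12\{\delta(b+\bar b),\chi\}=-\frac{m^2\delta^2}{\mu}J^{m-1}=-c_{m-1}J^{m-1}.$$
Terms of greater weight have degree at least $m$ in $(J,w')$, so they change $h(J,w'_*(J))$ only by $O(J^m)$.

The torus is again normal, and now $c_2=\dots=c_{m-1}=0$. Repeat at most $N-1$ times. ∎

After this step,
$$\partial_Jh(J,w'_*(J))=\Omega+O(J^N).\tag{3.4}$$

### 3.6. Destroying the torus

Take $k=k_n$ from Lemma 2.1(b) with $m=1$, and add
$$g_n=(k\cdot\omega-\Omega)J+\delta\big(ze^{-ik\cdot\theta}+\bar ze^{ik\cdot\theta}\big),\qquad\delta=e^{-(S+3)|k|}.$$
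These functions tend to zero for $|\operatorname{Im}\theta|\le S+2$. Put $s=\sigma/2$. Suppose that, along a subsequence, there are $\sigma$-tori $(\varphi+u,w)$ converging to $\mathcal T_l$. Then $\|u\|_s$ is bounded and $\|w\|_s\to0$. We derive a contradiction, with constants independent of $k$.

*The torus is exponentially close to $\mathcal T_l$.* Let $\varrho=\|w\|$, and form $\mathcal L$ from the new quadratic part. Then
$$\|\mathcal Lw\|\le C(\varrho^2+|k|\delta).$$
Estimate (2.3) holds uniformly for $j\ne\pm k$, and $|\hat w_{\pm k}|\le e^{-s|k|}$. If $\varrho^2\ge|k|\delta$, the proof of Lemma 2.2 gives $\varrho\le C\varrho^{3/2}+2e^{-s|k|}$. Otherwise $\varrho<(|k|\delta)^{1/2}$. In both cases, using (3.1),
$$\varrho\le Ce^{-s|k|},\qquad\varrho^N\le C\delta^3.$$

Up to errors $O(\delta^3)$, the equations of the torus are therefore
$$\partial_\omega u=\partial_Ih,\qquad\partial_\omega I=O(|k|\delta\varrho),\qquad\partial_\omega\zeta'=\mathbb J\partial_{\zeta'}h,\tag{3.5}$$
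$$(\partial_\omega-ik\cdot\omega)z=i(\partial_Jh-\Omega)z+i\delta e^{ik\cdot(\varphi+u)}.\tag{3.6}$$

*The nonlinear terms are negligible.* Write $A\lesssim B$ for $A\le C|k|^CB$, and put $\kappa=\delta e^{-s|k|}\ge\delta^2$. Let $\mathcal L'$ be the operator of §2 formed from $\mathcal H'$. Take $T$ to be a large multiple of $|k|$ in (2.1). For functions uniformly bounded on the strip of width $s$, this gives
$$\|g-\langle g\rangle\|\lesssim\|\partial_\omega g\|+\delta^3,\qquad\|g\|\lesssim\|\mathcal L'g\|+\delta^3.\tag{3.7}$$

By (3.6), $\partial_\omega J=O(\kappa)$. So $\|J-J_0\|\lesssim\kappa$, where $J_0=\langle J\rangle$. Put $v=w'-w'_*(J_0)$. Then
$$\partial_{w'}h=\mathcal H'v+O(\varrho|v|+|J-J_0|).$$
Equations (3.5) give $\|\mathcal L'v\|\lesssim\varrho\|v\|+\kappa$. Since $\varrho$ is exponentially small, (3.7) gives $\|v\|\lesssim\kappa$.

It now follows from (3.4), (3.5) and (3.7) that
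$$\|\partial_Jh-\Omega\|\lesssim\kappa,\qquad\|u-\langle u\rangle\|\lesssim\kappa.$$
Thus (3.6) becomes
$$(\partial_\omega-ik\cdot\omega)z=i\delta e^{ik\cdot\langle u\rangle}e^{ik\cdot\varphi}+o(\delta).$$
The $k$-th Fourier coefficient of the left side is zero. That of the right side has modulus $\delta(1+o(1))$, a contradiction.

Hence $(U_{l-1})$ holds for large $n$. This proves Proposition 3.1 and Theorem 1. ∎

## 4. Proofs of Theorems 2 and 3

Now $H_0=\omega\cdot I+\frac12|p|^2$. Resonant variables on which the perturbation does not depend can be projected away. So we may take $r=4$ in Theorem 2 and $r=2$ in Theorem 3.

### 4.1. A priori estimates

By Dirichlet's theorem there is a sequence of primitive $k\in\mathbb Z^d$ with $|k|\to\infty$ and
$$0<\lambda:=k\cdot\omega\le C/|k|.$$
Limits below are taken along this sequence. Given a vector field $A$ and a Morse function $V$ on $\mathbb T^r$, put
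$$P_k=-\lambda A(x)\cdot y+\lambda^2\Big(\tfrac12|A(x)|^2+V(x)+\delta\cos(k\cdot\theta)\sin x_1\Big),\qquad\delta=e^{-|k|^2}.$$
If $A,V$ are smooth, then $P_k\to0$ in $C^\infty$. If they are analytic, then $P_k\to0$ on a fixed complex neighbourhood of $\{p=0\}$.

Let $D=\lambda^{-1}\partial_\omega$, $\psi=k\cdot u$ and $B_{ab}=\partial_aA_b-\partial_bA_a$. An $\omega$-torus of $H_0+P_k$ satisfies
$$D^2X=B(X)DX-\nabla V(X)-\delta F,\qquad F=\cos(k\cdot\varphi+\psi)\cos(X_1)\,e_1,\tag{4.1}$$
$$D^2u=\delta\sin(k\cdot\varphi+\psi)\sin(X_1)\,k.\tag{4.2}$$

Let $\mathsf S_h$ be the Fourier multiplier $\phi(hj)$, where $\phi$ is smooth, even, supported in the unit ball, and equal to $1$ on the ball of radius $1/2$. Its convolution representation shows that
$$|g(\varphi)-g(\varphi')|\le C\max(|\varphi-\varphi'|,h)^\alpha\quad\Longrightarrow\quad\|g-\mathsf S_hg\|\le C'h^\alpha.$$
By (1.1), $\|\mathsf S_hg-\langle g\rangle\|\le Ch^{-d-\tau}\|\partial_\omega g\|$. We also use Landau's inequality $\|Dg\|^2\le C\|g\|\,\|D^2g\|$. Put
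$$\mu=\frac\alpha{\alpha+d+\tau},\qquad\nu=\frac1{5+2\tau}.$$

**Lemma 4.1.** *For $\omega$-tori of $H_0+P_k$ the following hold.*

*(a) If $[u]_\alpha\le L$, then $\operatorname{osc}\psi\to0$.*

*(b) If $d=2$ and the torus is a graph, then $\operatorname{osc}u\le C\delta^\nu$. In particular $\operatorname{osc}\psi\to0$.*

*(c) If $\operatorname{osc}X$ is bounded, so is $\|DX\|$. Moreover $\|X-x_*\|\le C(\sqrt{\operatorname{osc}X}+\delta)$ for some critical point $x_*$ of $V$.*

*(d) For either class of tori in Theorem 2, $\operatorname{osc}X\le C|k|^{-\mu}$ and*
$$\|X-\mathsf S_hX\|\le Ch^\alpha\qquad(h\ge\delta^\nu).\tag{4.3}$$

*Proof.* (a) By (4.2), $\|\partial_\omega^2u\|\le C\delta$. So $\operatorname{osc}u\le C(h^\alpha+h^{-d-2\tau}\delta)$. Take $h=|k|^{-2/\alpha}$.

(b) By (4.2), $u=\langle u\rangle+ge$ with $e=k/|k|$ and $\langle g\rangle=0$. Since the lift of $\mathrm{id}+u$ is injective, $s\mapsto s+g(\varphi+se)$ is increasing. Put $\eta=\|\partial_\omega g\|$. For $0\le s,t\le h\le1$,
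$$g(\varphi-se-t\omega)-h(1+\eta)\le g(\varphi)\le g(\varphi+se+t\omega)+h(1+\eta).$$
Average in $(s,t)$ against a fixed smooth probability density on $[0,1]^2$, rescaled to $[0,h]^2$. The vectors $e$ and $\omega$ are uniformly transverse, and $|\hat g_j|\le C|j|^\tau\eta$. Hence
$$\|g\|\le h+Ch^{-2-\tau}\eta.$$
Landau's inequality gives $\eta^2\le C\delta\|g\|$, so $\|g\|\le C(h+h^{-4-2\tau}\delta)$. Take $h=\delta^\nu$.

(c) Landau's inequality and (4.1) give $\|DX\|^2\le C\operatorname{osc}X\,(1+\|DX\|)$. So $\|DX\|\le C\sqrt{\operatorname{osc}X}$. Averaging (4.1) gives $\|\nabla V(X)\|\le C(\sqrt{\operatorname{osc}X}+\delta)$. The claim follows because $V$ is Morse.

(d) Estimate (4.3) is immediate if $[X]_\alpha\le L$. In the graph case it follows from $X=\Xi\circ(\mathrm{id}+u)$ and (b). In both cases $\operatorname{osc}X$ is bounded, so (c) gives $\|\partial_\omega X\|\le C/|k|$. Hence $\operatorname{osc}X\le C(h^\alpha+h^{-d-\tau}/|k|)$. Take $h=|k|^{-\mu/\alpha}$. ∎

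### 4.2. A planar model, and the proof of Theorem 3

Let $v\in C^\infty(\mathbb T)$ have exactly two critical points, $0$ and $\pi$, with $v''=1/3$ near $0$ and $v''=-1/3$ near $\pi$. Put $V_0=v(x_1)+v(x_2)$. At a critical point $x_*$ its Hessian is $\operatorname{diag}(s_1,s_2)$, with $s_1,s_2\in\{\pm1/3\}$.

Choose a smooth $A_0$ on $\mathbb T^2$ that near each $x_*$, in the coordinate $\xi=x-x_*$, equals
$$A_0=(0,b\,\xi_1),\qquad b=\sqrt{(1-s_1)(1-s_2)}.$$
With $(A,V)=(A_0,V_0)$, equation (4.1) near $x_*$ reads $\mathcal M\xi=-\delta F$. The operator $\mathcal M$ multiplies the $j$-th Fourier coefficient by the Hermitian matrix
$$\mathcal M(t)=\begin{pmatrix}s_1-t^2&-ibt\\ ibt&s_2-t^2\end{pmatrix},\qquad t=\frac{j\cdot\omega}\lambda.$$
We have
$$\det\mathcal M(t)=(t^2-1)(t^2-s_1s_2).$$
Its real roots are simple and lie in $\{\pm1,\pm\frac13\}$. Since $k$ is primitive, $t=\pm\frac13$ does not occur. In the complex coordinate
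$$z=\sqrt{1-s_1}\,\xi_1-i\sqrt{1-s_2}\,\xi_2,$$
the kernel of $\mathcal M$ consists of the functions $\eta_a$ given by $z=ae^{ik\cdot\varphi}$, $a\in\mathbb C$. For $|a|\le1$,
$$\langle F\cdot\eta_a\rangle=\pm\frac{\operatorname{Re}(ae^{-i\langle\psi\rangle})}{2\sqrt{1-s_1}}+O(\operatorname{osc}\psi+\|\xi\|).\tag{4.4}$$

The range of $\mathcal M$ is orthogonal to its kernel. Take $a=e^{i\langle\psi\rangle}$ in (4.4) and use Lemma 4.1(c). We obtain $c_0>0$ such that, for large $k$,
$$H_0+P_k\text{ has no }\omega\text{-torus with }\operatorname{osc}X\le c_0\text{ and }\operatorname{osc}\psi\le c_0.\tag{4.5}$$
Together with Lemma 4.1(b), this proves Theorem 3(b).

For Theorem 3(a), let $\varepsilon_n=4^{-n}$. Let $\chi$ be smooth, supported in $(\frac12,2)$, and equal to $1$ near $1$. Define
$$f=-I_1+g,\qquad g=\sum_n\varepsilon_n^{-1}\chi(I_1/\varepsilon_n)P_{k_n}.$$
If $|k_n|$ grows fast enough, then $g$ is $C^\infty$ and flat at $I_1=0$.

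Consider an $\omega$-torus for $\varepsilon=\varepsilon_n$ with $\|K-K_\beta\|_{C^\alpha}\le L$, and put $\iota=\|I_1\|$. Flatness gives $\|\partial_\omega I_1\|\le C\varepsilon\iota^{1/\mu}$. The smoothing estimates then give
$$\operatorname{osc}I_1\le C\|\partial_\omega I_1\|^\mu\le C\varepsilon^\mu\iota.$$
Averaging the equation for $\theta_1$ gives $\langle I_1\rangle=\varepsilon+O(\varepsilon\iota)$. Hence $I_1=\varepsilon(1+o(1))$ on the torus.

In that region $H_0+\varepsilon_nf$ equals $H_0+P_{k_n}$, up to a constant and a translation of $I_1$. Lemma 4.1(a),(d) now contradicts (4.5). ∎

### 4.3. An analytic model

An analytic model cannot be exactly linear near its equilibria. We instead make it linear to high order along a compact surface filled with resonant orbits.

On $\mathbb T^4=\mathbb T^2\times\mathbb T^2$ put
$$A^{(1)}=(A_0(x'),2A_0(x'')),\qquad V^{(1)}=V_0(x')+4V_0(x'').$$
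At each of the sixteen critical points, the multiplier is $\mathcal M(t)=\mathcal M'(t)\oplus4\mathcal M''(t/2)$, where $\mathcal M'$ and $\mathcal M''$ are planar multipliers. The real roots of its determinant are simple and lie in $\{\pm\frac13,\pm\frac23,\pm1,\pm2\}$.

Use the complex coordinates $(z_1,z_2)$ of the two factors. The kernel of $\mathcal M$ consists of the functions
$$\mathsf R_{k\cdot\varphi}\,a,\qquad a\in\mathbb C^2,\qquad\mathsf R_t(z_1,z_2)=(e^{it}z_1,e^{2it}z_2).$$
Let $\Pi$ be the $L^2$-orthogonal projection onto this kernel. For a root $n/3$, condition (1.1) gives $|j\cdot\omega/\lambda-n/3|\ge c\,|3j-nk|^{-\tau}$ unless $3j=nk$. The exceptions are $j=\pm k,\pm2k$, where the multiplier is a fixed Hermitian matrix. Therefore
$$\|\mathsf S_h\xi-\Pi\xi\|\le Ch^{-d-\tau}\|\mathcal M\xi\|\qquad\big(h\le1/(4|k|)\big).\tag{4.6}$$

In each of the sixteen charts, define for small $r_0>0$
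$$\Sigma=\{r_0(t\zeta,\zeta^2):\ \zeta\in\mathbb C,\ t\in\mathbb R,\ |\zeta|^2+t^2=1\}.$$
The parametrization is an immersion of the sphere that identifies exactly the antipodal points. So $\Sigma$ is an analytically embedded projective plane. It is invariant under the action $\mathsf R$, contains $0$, and has tangent plane $\mathbb C\times\{0\}$ there.

Let $\Delta$ be the distance to $\Sigma$ in $\mathbb C^2$. Put $m=3/\mu$, and fix an integer $N$ with
$$2N-1\ge\max\{m/\nu,\ 2+m(d+\tau)\}.\tag{4.7}$$
The function $U=\Delta^{2N}$ is analytic near $\Sigma$ and is $\mathsf R$-invariant. Add $\kappa U$, cut off away from $\Sigma$, to $V^{(1)}$ in each chart. Here $\kappa>0$ is a small constant. Call the result $V^{(2)}$.

**Lemma 4.2.** *Let $\Sigma\subset\mathbb T^r$ be a compact analytic submanifold, let $g\in C^\infty(\mathbb T^r)$ be analytic near $\Sigma$, and let $n\ge1$. Then $g$ is a $C^2$-limit of analytic functions $\tilde g$ with $\tilde g-g=O(\operatorname{dist}(\cdot,\Sigma)^n)$.*

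*Proof.* We use Cartan's Theorems A and B [Ca]: on a closed analytic submanifold of Euclidean space, such as $\mathbb T^r$, a coherent analytic sheaf is generated by its global sections and has $H^1=0$.

Let $\mathcal I$ be the $n$-th power of the ideal sheaf of $\Sigma$, which is coherent. The function $g$ defines a section of $\mathcal O/\mathcal I$. By Theorem B it lifts to a global analytic function $g_0$.

By Theorem A and compactness, finitely many global sections $f_l$ generate $\mathcal I$. A partition of unity gives $g-g_0=\sum h_lf_l$ with smooth $h_l$. Approximate the $h_l$ by trigonometric polynomials. ∎

Apply the lemma to the union of the sixteen surfaces. We obtain analytic $A,V$, which are $C^2$-close to $A^{(1)},V^{(2)}$ and agree with them up to $O(\Delta^{2N+1})$. For small $\kappa$ and a close enough approximation, $V$ is Morse and has the same sixteen critical points as $V^{(1)}$. We use these $A,V$ in $P_k$.

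### 4.4. Proof of Theorem 2

Suppose that tori of one of the two stated classes exist for infinitely many $k$. By Lemma 4.1, after passing to a subsequence,
$$\operatorname{osc}\psi\to0,\qquad\|DX\|\le C,\qquad\|\xi\|\le C|k|^{-\mu/2},$$
where $\xi=X-x_*$ for a fixed critical point $x_*$. Equation (4.1) becomes
$$\mathcal M\xi=-\kappa\nabla U(\xi)-\delta F+O(\Delta(\xi)^{2N}).\tag{4.8}$$
Put
$$\rho=\max\big\{\|\Delta(\xi)\|,\ \delta^{1/(2N-1)}\big\}\le C|k|^{-\mu/2}.$$
Then $\|\mathcal M\xi\|\le C\rho^{2N-1}$.

Take $h=\rho^m$. By (4.7), $\delta^\nu\le h\le C|k|^{-3/2}$. Estimates (4.3), (4.6) and (4.7) give
$$\xi=\mathsf R_{k\cdot\varphi}\,a+O(\rho^2)$$
for some $a\in\mathbb C^2$ tending to $0$. Since $\Delta$ is $\mathsf R$-invariant, $\Delta(\xi)=\Delta(a)+O(\rho^2)$. Since $D^2U=O(\Delta^{2N-2})$, we also have
$$\nabla U(\xi)=\nabla U(\mathsf R_{k\cdot\varphi}\,a)+O(\rho^{2N}).$$

Pair (4.8) with the kernel element $\mathsf R_{k\cdot\varphi}\,b$, where $b=(b_1,b_2)$ and $|b|\le1$. The invariance of $U$ and (4.4) give, uniformly in $b$,
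$$\kappa\,dU(a)\,b\ \pm\ \delta\,\frac{\operatorname{Re}(b_1e^{-i\langle\psi\rangle})}{2\sqrt{1-s_1}}=o(\rho^{2N-1}).\tag{4.9}$$

In $\mathbb C^2$, the gradient of $U$ at $a$ has length $2N\Delta(a)^{2N-1}$. It is normal to $\Sigma$ at a point tending to $0$. Its $z_2$-component therefore has asymptotically the full length.

Taking $b_1=0$ in (4.9) gives $\Delta(a)=o(\rho)$, and hence $\|\Delta(\xi)\|=o(\rho)$. Taking next $b=(e^{i\langle\psi\rangle},0)$ gives $\delta=o(\rho^{2N-1})$. Together these contradict the definition of $\rho$. ∎
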